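\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prp}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\chb}{\underline{\chi}}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cY}{\mathcal Y}
\newcommand{\bD}{\bar D}
\newcommand{\R}{\mathbb R}
\newcommand{\ls}{\lesssim}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Rm}{\mathrm{Rm}}
\newcommand{\Ric}{\mathrm{Ric}}
\title{Stability of Minkowski space-time with a translation space-like Killing field for data small in $H^{\frac32+}$}
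\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove the global nonlinear stability of Minkowski space-time for the polarized Einstein vacuum equations with a translation Killing field, assuming only that the scalar field is small in a weighted space $H^{1+s}$ with $s>\frac12$. The data are smooth, but their higher norms, including the $L^2$ norm of the curvature, may be arbitrarily large. The solution is causally geodesically complete, and its future is foliated by light cones without caustics. This last property fails for every $s<\frac12$. The proof rests on two estimates for the linear wave equation, at the levels $H^1$ and $H^2$, which use no derivative of the connection coefficients and can therefore be interpolated.
\end{abstract}

\section{Introduction}

For polarized metrics with a space-like translation symmetry, the $3+1$ vacuum equations are equivalent to the $2+1$ dimensional system
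\begin{equation}\label{sys}
\Box_g\phi=0,\qquad \Ric(g)=d\phi\otimes d\phi .
\end{equation}
This paper is about solutions close to the Minkowski solution on $\R^{2+1}$. They are not asymptotically flat in $3+1$ dimensions, so the stability theorems \cite{CK,LR} and their extensions to weak decay \cite{LOW,Shen} do not apply.

Huneau \cite{H2} proved that data which are small in $H^{N+1}_\delta\times H^N_{\delta+1}$, with $N\geq40$ and $\frac12<\delta<1$, give solutions up to the time $\exp(\ep^{-1/2})$. In \cite{H3} she obtained global existence for compactly supported data which are small in $H^{27}\times H^{26}$. Large data are understood under an additional rotation symmetry \cite{ABS,AGS}. At low regularity, the results we know of for \eqref{sys} are local in time. Well-posedness in $H^{\frac74+}$ follows from \cite{ST}, as noted in \cite{LV}, and Touati \cite{Tou} proved a blow-up criterion at the level $H^2$. Without symmetry, the $L^2$ norm of the curvature controls the local problem \cite{KRS}.

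We prove global stability for any real $N>\frac12$ and any $\delta\geq-\frac12$, with no support condition.

\subsection{Einstein equations along light cones}
In dimension three the Ricci tensor determines the curvature. If a frame is parallel along the generators of a family of light cones, its connection coefficients are therefore integrals of quadratic expressions in $d\phi$ along these generators. To bound them we need the trace of $d\phi$ on a curve of a two-dimensional cone, which costs a little more than half a derivative.

We show that these bounds are enough to estimate any solution of $\Box_g\varphi=0$, both in $H^1$ and in $H^2$. Since the equation for $\phi$ is linear once $g$ is given, we can split $\phi$ into frequency pieces and interpolate. This recovers the traces.

\subsection{The initial data}
Let $1=\sum_{j\geq0}\Upsilon_j$ be a dyadic partition of unity on $\R^2$, with $\langle x\rangle\approx2^j$ on the support of $\Upsilon_j$. We set
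\[
\|f\|^2_{H^s_\delta}=\sum_j2^{2j(\delta+1)}\|(\Upsilon_jf)(2^j\cdot)\|^2_{H^s}.
\]
For integer $s$ this is equivalent to the norm $\sum_{|I|\leq s}\|\langle x\rangle^{\delta+|I|}\partial^If\|_{L^2}$ used in \cite{H2}.

An initial data set on $\Sigma=\R^2$ consists of a metric $\bar g$, a second fundamental form $K$, the value $\phi_0$ of $\phi$ and its unit normal derivative $\phi_1$. They satisfy
\begin{equation}\label{constraints}
\mathrm{Gauss}(\bar g)+{\det}_{\bar g}K=\tfrac12(\phi_1^2+|d\phi_0|^2_{\bar g}),\qquad \dv K-d\tr K=-\phi_1d\phi_0 .
\end{equation}
Let $\rho=|x|$, $k=\bar g-dx_1^2-dx_2^2$ and $k_\rho=k(\partial_\rho,\cdot)$.

\begin{df}
The data are $(\ep,\mu)$-conical if, in Cartesian components,
\begin{align*}
|k|+\langle x\rangle(|\partial k|+|K|)&\leq\ep&&\text{on }\R^2,\\
|k_\rho|+\rho\,(|\partial k_\rho|+|K(\partial_\rho,\cdot)|)&\leq\ep\rho^{-\mu}&&\text{for }\rho\geq1 .
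\end{align*}
\end{df}

The angular components are not required to decay faster, which leaves room for a deficit angle and a linear momentum. The data of \cite{H2,H3} are of this kind. After a change of coordinates in the unit disc, which multiplies $\ep$ by a constant, we may and do assume $k(0)=0$.

\subsection{Some basic tools}
\paragraph{The maximal development}
We use three standard facts \cite{CBG,Ring,Sb}. Smooth data have a unique maximal globally hyperbolic development $(M,g,\phi)$. The domain of dependence of an acausal space-like disc in $M$ is the maximal development of the data induced on that disc. Compact parts of a development are stable under perturbations of the data which are small in $C^8$.

\paragraph{Coordinates and frames}
Let $O$ be the origin of $\Sigma$ and $n$ the future unit normal. The \emph{axis} is the geodesic issued from $O$ with velocity $n$, and $u\geq0$ is its proper time. Transport $(n,\partial_1,\partial_2)$ in parallel along it to get $(E_0,E_1,E_2)$. At the point of parameter $u$, for each angle $\theta$, set
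\[
L=E_0+\cos\theta\,E_1+\sin\theta\,E_2,\qquad N=E_0-\tfrac12L,\qquad e=-\sin\theta\,E_1+\cos\theta\,E_2 .
\]
For $u<0$ we start instead from the point of $\Sigma$ with polar coordinates $(-u,\theta)$. With $\ell=|d\rho|_{\bar g}$ and $\nu=\ell^{-1}\nabla\rho$, we set there
\[
L=\ell(n+\nu),\qquad N=(n-\nu)/(2\ell),\qquad e=\partial_\theta/|\partial_\theta| .
\]
In both cases we follow the null geodesic with velocity $L$, called a \emph{generator}, and transport $(L,N,e)$ in parallel. The affine parameter $r$ starts at $r_0=\max(-u,0)$. Let $\Phi(u,r,\theta)$ be the point reached, and let $C_u$ be the cone of constant $u$. We identify $(u,r,\theta)$ with the point $t=u+r$, $x=r(\cos\theta,\sin\theta)$ of the half-space $\{t\geq0\}$.

The only nonzero products are $g(L,N)=-1$ and $g(e,e)=1$. By the Gauss lemma $du=-g(L,\cdot)$, so $Nu=1$ and $Lu=eu=0$. Moreover
\[
\partial_r=L,\qquad \partial_\theta=a(e-cL)
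\]
for some functions $a,c$. Focal points are the zeros of $a$ with $r>0$. Before them the volume form is $du\,dA$ with $dA=a\,dr\,d\theta$. We have $er=c$ and
\begin{equation}\label{conn}
\begin{aligned}
\nabla_eL&=\chi e-\zeta L,&\nabla_eN&=\chb e+\zeta N,&\nabla_ee&=\chi N+\chb L,\\
\nabla_NL&=\zeta e+\omega L,&\nabla_NN&=\xi e-\omega N,&\nabla_Ne&=\zeta N+\xi L .
\end{aligned}
\end{equation}
The same $\zeta$ appears in both lines because $\nabla L$ is symmetric. In Minkowski space $\zeta,\omega,\xi,N\theta$ vanish, and so do
\[
\check\chi=\chi-\frac1r,\qquad \check{\chb}=\chb+\frac1{2r},\qquad y=Nr+\frac12+r\omega .
\]
Our weights are
\[
q=2+|u|,\qquad v=1+r+\frac u2,\qquad \tau=\sqrt{qv},\qquad \vt=\sqrt{q/v}.
\]
Note that $v\approx r+q$ and $\vt\leq\sqrt2$. Finally we put
\[
\gamma(u,r)=\sup_{r_0\leq r'\leq r,\ \theta}\Big(|\omega|+|\xi|+|N\theta|+\frac vq|\zeta|+\frac{|y|}\tau\Big)(u,r',\theta).
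\]
We write $\phi_L=L\phi$, and similarly for the other frame components.

\subsection{Main Result}
\begin{thm}\label{main}
Let $s>\frac12$ and $\mu>0$. For every small enough $\beta>0$ there are $\ep_0,C>0$ with the following property. Consider a smooth $(\ep,\mu)$-conical initial data set with
\begin{equation}\label{small}
\|\phi_0\|_{H^{1+s}_{-1/2}}+\|\phi_1\|_{H^s_{1/2}}\leq\ep\leq\ep_0 .
\end{equation}
\begin{enumerate}
\item Its maximal development is future and past causally geodesically complete.
\item The map $\Phi$ is a homeomorphism from $\{t\geq0\}$ onto $J^+(\Sigma)$, the generators have no focal points, and
\begin{equation}\label{geom}
\begin{gathered}
\Big|\frac ar-1\Big|+|c|\leq C\ep\frac rv,\qquad |\check\chi|\leq C\ep\frac\vt v,\qquad|\check{\chb}|+|\zeta|\leq\frac{C\ep}v,\\
\big\|q^{\frac12+\beta}\sup_r\gamma(u,r)\big\|_{L^2(du)}\leq C\ep .
\end{gathered}
\end{equation}
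\item We have $|\phi|\leq C\ep v^{-\frac12+\beta}$ and
\[
\sup_{u,\theta}\int\big(v^{2-2\beta}\phi_L^2+vq^{1-2\beta}\phi_e^2\big)dr+\int\Big(\sup_\theta\int qv^{-4\beta}\phi_N^2\,dr\Big)du\leq C\ep^2 .
\]
\end{enumerate}
\end{thm}

As in \cite{H2}, the scalar field can be prescribed freely.

\begin{cor}\label{free}
Let $s>\frac12$ and $\delta>-\frac12$. If $(\phi_0,\dot\phi)$ is smooth and small enough in $H^{1+s}_\delta\times H^s_{\delta+1}$, there is a solution of \eqref{constraints} with $\bar g=e^{2\lambda}(dx_1^2+dx_2^2)$ and $\phi_1=e^{-\lambda}\dot\phi$ to which Theorem \ref{main} applies, after a radial change of coordinates.
\end{cor}

The exponent $\frac12$ cannot be lowered in this statement.

\begin{prp}\label{sharp}
For $0\leq s<\frac12$ and every $\ep>0$, there are smooth $(\ep,1)$-conical data whose norm \eqref{small} is at most $\ep$, and for which a generator of $C_0$ has a focal point.
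\end{prp}

\paragraph{Comments on Theorem \ref{main}}
\begin{itemize}
\item Smoothness is only a qualitative assumption. For instance $\phi_0=\ep h^sf(x/h)$, with $f\in C_c^\infty$ and $s<1$, is allowed uniformly as $h\to0$, although $\|\phi_0\|_{H^2}$ and $\|\partial\phi_0\|_{L^\infty}$ tend to infinity. We make no claim about uniqueness for data which are not smooth.
\item One would like smallness of the energy ($s=0$) to imply completeness. This would be the small data case of the conjecture discussed in \cite{AGS,H3}, and we do not prove it. Proposition \ref{sharp} does not contradict it, but shows that a proof has to deal with caustics. The endpoint $s=\frac12$ and the non polarized case are not treated either.
\end{itemize}

\paragraph{Similarities with earlier work}
\begin{itemize}
\item The gauge is that of Newman and Unti \cite{NU}. Luk, Oh and Warnick \cite{LOW} normalized it on a central geodesic to prove stability in $3+1$ dimensions, at high regularity. It is their observation that coefficients such as $Nr$, which grow in $r$ but are integrable in $u$, do no harm once the bootstrap region is adapted to them.
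\item Controlling light cones by traces along their generators is the strategy of \cite{KR}. Our multiplier is Morawetz's scaling field with a ghost weight \cite{Ali}, in the spirit of \cite{DR}.
\end{itemize}

\paragraph{Differences with \cite{H2,H3}}
\begin{itemize}
\item We solve no wave equation for the metric and use no background metric. The function $b(\theta)$, whose regularity limits the time in \cite{H2}, does not appear.
\item We commute once, and covariantly, so that derivatives of the connection enter only through the curvature.
\end{itemize}

Section \ref{struct} collects the equations. Section \ref{boot} sets up the bootstrap and deduces Theorem \ref{main} from three propositions, which are proved in Sections \ref{transport} to \ref{ext}. Corollary \ref{free} and Proposition \ref{sharp} are proved in the appendices.

\section{Structure of the equations}\label{struct}
We may assume $s\leq\frac35$ and $\mu\leq\frac12$. We fix $\sigma\in(\frac12,s)$ and $0<\beta\leq\min(\sigma-\frac12,\frac\mu2)$, so that $\beta<\frac1{10}<\frac{1-\sigma}4$. Implicit constants depend only on these parameters, except in Section \ref{ext}.

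\subsection{The equations along the generators}
With $\mathcal P=d\phi\otimes d\phi-\frac14g^{-1}(d\phi,d\phi)g$, the curvature of a solution of \eqref{sys} is
\begin{equation}\label{riem}
\begin{split}
g(\Rm(A,B)A',B')={}&\mathcal P(A,B')g(B,A')+\mathcal P(B,A')g(A,B')\\
&-\mathcal P(A,A')g(B,B')-\mathcal P(B,B')g(A,A').
\end{split}
\end{equation}
From \eqref{conn} we get $[L,e]=-\chi e+\zeta L$ and $[L,N]=-\zeta e-\omega L$. Hence each vector $B$ of the frame satisfies
\[
\nabla_L\nabla_eB=\Rm(L,e)B-\chi\nabla_eB,\qquad\nabla_L\nabla_NB=\Rm(L,N)B-\zeta\nabla_eB .
\]
Taking components, and applying the commutators to $r$ and $\theta$, we find
\begin{equation}\label{tr}
\begin{gathered}
La=a\chi,\qquad L\chi=-\chi^2-\phi_L^2,\qquad L(a\zeta)=-a\phi_L\phi_e,\qquad L(a\chb)=\tfrac12a\phi_e^2,\\
L(ac)=a\zeta,\qquad L(N\theta)=-\zeta/a,\qquad L\xi=-\zeta\chb+\phi_e\phi_N,\\
L\omega=\zeta^2+\phi_L\phi_N+\tfrac12\phi_e^2,\qquad Ly=-\zeta c+rL\omega .
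\end{gathered}
\end{equation}

On the axis all the quantities in \eqref{geom} start from zero. On $\Sigma$ we have $c=0$, $a=|\partial_\theta|$ and $N=L/(2\ell^2)-\nu/\ell$. So $Nr=1/(2\ell^2)-1$ and $N\theta=-\nu\theta/\ell$, while $\zeta,\omega,\xi$ are linear in $d\ell$ and $K(\nu,\cdot)$. The coefficients $\chi,\chb$ are combinations of $K(e,e)$ and of the curvature of the circles, which is $\rho^{-1}+O(\ep/q)$. The conical condition and $k(0)=0$ thus give
\begin{equation}\label{init}
|a/r-1|\ls\ep r/q,\qquad|\check\chi|+|\check{\chb}|\ls\ep/q,\qquad\gamma\ls\ep q^{-1-\mu}\qquad\text{on }\Sigma .
\end{equation}

\subsection{The Cartesian frame and the vector fields}
We extend the frame of the axis by $E_0=N+\frac12L$ and $E_1+iE_2=e^{i\theta}(\frac12L-N+ie)$. It is orthonormal and Lipschitz, and $|\cdot|$ denotes the norm of the components of a tensor in it. Its connection form $\Gamma$ vanishes on $L$. Up to a rotation, its components are
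\[
\big(\chb+\tfrac12\chi,\ -\zeta,\ \tfrac12\chi-\chb-\tfrac1a\big)\ \text{ on }e,\qquad\big(\xi+\tfrac12\zeta,\ \omega,\ \tfrac12\zeta-\xi-N\theta\big)\ \text{ on }N .
\]
So wherever \eqref{geom} holds,
\begin{equation}\label{Gamma}
\Gamma(L)=0,\qquad|\Gamma(e)|\ls\ep/v,\qquad|\Gamma(N)|\ls\gamma,\qquad|Nr+\tfrac12|\ls v\gamma .
\end{equation}

For a Lipschitz function $f(u)$ with $|f|\ls q$, let $X_f=fN+\tilde fL$, where $\tilde f=r+\frac12f$. By \eqref{conn},
\begin{equation}\label{DX}
\nabla_AX_f=A+(f'-1)(Au)E_0+\pi_A,
\end{equation}
where $\pi_L=0$ and
\begin{align*}
\pi_e&=(c-\tilde f\zeta)L+(f\check{\chb}+\tilde f\check\chi)e+f\zeta N,\\
\pi_N&=(y+\tfrac12f\omega)L+(f\xi+\tilde f\zeta)e-f\omega N .
\end{align*}
We identify vectors with one-forms. We write $A=O_*(m)$ if $A=A^LL+A^NN+A^ee$ with $\vt|A^L|+|A^N|+|A^e|\ls m$. Since $L\wedge L=0$,
\begin{equation}\label{wedge}
|O_*(m)\wedge O_*(m')|\ls\vt^{-1}mm' .
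\end{equation}
Wherever \eqref{geom} holds we have
\begin{equation}\label{pi}
\pi_e=O_*(\ep\vt),\qquad\pi_N=O_*(q\gamma).
\end{equation}

\section{Bootstrap assumptions and proof of Theorem \ref{main}}\label{boot}
\subsection{Bootstrap assumptions}
\paragraph{The region}
Let $\mathcal O\subset\{t\geq0\}$ be the open set of points up to which the generator exists in $M$ and has no focal point. For $R_0>0$ we solve
\begin{equation}\label{ode}
R'(u)=-\tfrac34-\ep^{-\frac12}(v\gamma)(u,R(u)),\qquad R(-R_0)=R_0 .
\end{equation}
The right-hand side is locally Lipschitz in $R$. By \eqref{init} and \eqref{tr} it exceeds $-1$ on $\Sigma$ and near $O$. So the curve $r=R(u)$ leaves $\Sigma$ and never returns to it. If it reaches the axis inside $\mathcal O$, we set
\[
\cD=\cD_{R_0}=\{u\geq-R_0,\ r_0\leq r\leq R(u)\},\qquad\cH=\{r=R(u)\},\qquad\bar\gamma(u)=\gamma(u,R(u)).
\]
These compact regions increase with $R_0$. From now on all integrals are restricted to $\cD$.

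\paragraph{The norms}
Let $W=m(u)v^{-\beta}$, where $m=q^{-\beta}$ for $u\geq0$ and $m=(q/4)^\beta$ for $u\leq0$. Then
\[
m'/m=-\beta/q,\qquad W\approx1\text{ on }\Sigma,\qquad W\gtrsim\tau^{-2\beta}=q^{-2\beta}\vt^{2\beta}.
\]
We put $\Lambda=(Wq)^{1/2}v$. We denote by $L^pL^{p'}$ the space $L^p(du/q)$ with values in $L^{p'}(C_u,dA/v^2)$. For a one-form $\psi$ let
\[
|\psi|_\cT=\vt^{-1}|\psi_L|+|\psi_e|,\qquad|\psi|_\cV=|\psi|_\cT+\vt|\psi_N| .
\]
We fix the exponents
\[
p_0=\frac2{1-\sigma},\qquad p_2=\frac{4\sigma+2}{2\sigma-1},\qquad\frac1{p_1}=\frac{1-\sigma}2+\frac\sigma{p_2},\qquad\text{so that}\quad\frac2{p_1}+\frac1{p_2}=\frac12 .
\]
The seminorm $\cY[\varphi]$ is the sum of
\begin{gather*}
\cY_1=\sup_{u,\theta}\Big(\int(v^{2-2\beta}\varphi_L^2+vq^{1-2\beta}\varphi_e^2)\,dr\Big)^{\frac12},\qquad
\cY_2=\Big(\int\sup_\theta\int qv^{-4\beta}\varphi_N^2\,dr\,du\Big)^{\frac12},\\
\cY_3=\big\|\Lambda(|d\varphi|_\cT+\vt^{\sigma/2}|d\varphi|_\cV)\big\|_{L^{p_0}L^{p_1}} .
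\end{gather*}
We call $R_0$ \emph{admissible} if $\cD_{R_0}$ is defined, is contained in $\mathcal O$, and
\begin{equation}\label{BA}
\cY[\phi]\leq\ep^{\frac12}.
\end{equation}
For a solution of $\Box_g\varphi=0$ with data $(\varphi_0,\varphi_1)$ we set $I_j=\|\varphi_0\|_{H^{1+j}_{-1/2}}+\|\varphi_1\|_{H^j_{1/2}}$, $j=0,1$.

\subsection{Proof of Theorem \ref{main}}
The three following propositions are proved in Sections \ref{transport}, \ref{improve} and \ref{ext}.

\begin{prp}\label{pgeom}
If $R_0$ is admissible, then \eqref{geom} holds in $\cD$. In particular $\|\bar\gamma\|_{L^1}\ls\ep$.
\end{prp}

\begin{prp}\label{plin}
If $R_0$ is admissible, every smooth solution of $\Box_g\varphi=0$ with $I_1<\infty$ satisfies $\cY[\varphi]\ls I_0^{1-\sigma}I_1^\sigma$.
\end{prp}

\begin{prp}\label{pext}
If all $R_0<R_*$ are admissible, with $R_*<\infty$, then the closure of $\bigcup_{R_0<R_*}\cD_{R_0}$ lies in $\mathcal O$.
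\end{prp}

We first draw a consequence of Proposition \ref{pgeom}.

\begin{lm}\label{embed}
If $R_0$ is admissible, $\Phi$ embeds $\cD$ in $M$. A past directed causal curve issued from $\Phi(\cD)$ stays in $\Phi(\cD)$ until it reaches $\Sigma$.
\end{lm}
\begin{proof}
The map $\Phi$ is locally bi-Lipschitz. Indeed it is a local diffeomorphism off the axis and $C_0$, it sends the two sides of $C_0$ to opposite sides of the light cone of $O$, and its differential tends to an isometry at the axis.

For $\mathbf t=r-R(u)$, \eqref{Gamma} and \eqref{ode} give
\begin{equation}\label{timef}
L\mathbf t=1,\qquad|e\mathbf t|\ls\ep,\qquad N\mathbf t=Nr-R'\approx|R'|,\qquad N\mathbf t\geq\tfrac14 .
\end{equation}
So $\mathbf t$ decreases along past directed causal curves, and such curves lift to $\cD$ until they reach $\Sigma$. If two points have the same image, lift from both of them one time-like curve going down to $\Sigma$. The two lifts end at the same point, so they coincide.
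\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
\emph{The bootstrap.} Small values of $R_0$ are admissible. Let $R_0$ be admissible. Apply a Littlewood--Paley decomposition to each function $(\Upsilon_j\phi_i)(2^j\cdot)$, multiply by a cut-off equal to one on its support, scale back and sum in $j$. This writes the data of $\phi$ as a series, convergent in $C^\infty_{loc}$, whose $l$-th term has $I_0\ls2^{-ls}\ep$ and $I_1\ls2^{l(1-s)}\ep$. The corresponding solutions of the linear wave equation on $M$ add up to $\phi$. Proposition \ref{plin} gives
\[
\cY[\phi]\ls\ep\sum_{l\geq0}2^{l(\sigma-s)}\ls\ep,
\]
which improves \eqref{BA}. The region $\cD$ and the quantity $\cY[\phi]$ depend continuously on $R_0$. With Proposition \ref{pext}, it follows that every $R_0$ is admissible.

Along $\cH$ we have $dv/du=-\frac14-\ep^{-1/2}v\bar\gamma$. Since $\|\bar\gamma\|_{L^1}\ls\ep$, this gives $R(u)\geq R_0/20-1$ for $u\leq R_0/4$. So the regions exhaust the half-space, and \eqref{geom} and the integral bounds of (3) hold everywhere.

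By $\cY_1$ we have $\int_r^\infty|\phi_L|\,dr'\ls\ep v^{-1/2+\beta}$, so $\phi$ has a limit along each generator, uniformly in $\theta$. This limit is zero, because $\int_{C_u}Wv^{-1}\phi^2dA$ is finite by \eqref{level0} below. This proves (3).

\emph{Completeness.} Consider a future causal geodesic issued from $\Sigma$, with velocity $V$ and energy $V^0=V^L+\frac12V^N$. Then $V^N=\dot u\geq0$ and $|V^e|\ls V^0$. Write now $\bar\gamma=\sup_r\gamma$. From $\dot v=V^L+cV^e+(Nr+\frac12)\dot u$ we get
\[
(1-C\ep)V^0\leq\dot v+\tfrac12\dot u+Cv\bar\gamma\dot u,\qquad\dot v\ls V^0+v\bar\gamma\dot u .
\]
By \eqref{Gamma}, the derivative of $\log V^0$ is $O(\bar\gamma\dot u+\ep V^0/v)$. We integrate, using the first inequality and $v\geq q/2$. This gives $V^0\leq C'v^{C\ep}$, where $C'$ depends on the geodesic. The second inequality and Gronwall's lemma then bound $v$ on bounded affine intervals. The sets $\{v\leq\text{const}\}$ are compact, so the geodesic is future complete and stays in the image of $\Phi$.

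Every point of $J^+(\Sigma)$ lies on such a geodesic, so $\Phi$ is onto. It is injective by Lemma \ref{embed}. Every inextendible causal geodesic meets $\Sigma$, and the hypotheses are invariant under time reversal. This concludes the proof of Theorem \ref{main}.
\end{proof}

\section{The transport equations}\label{transport}
\begin{proof}[Proof of Proposition \ref{pgeom}]
We work along one generator. There $v\approx q$ at $r=r_0$, and $r'/v(r')\ls r/v(r)$ for $r'\leq r$. By \eqref{BA},
\begin{equation}\label{flux}
\int v^{2-2\beta}\phi_L^2\,dr\leq\ep,\qquad\int v(\phi_L^2+\phi_e^2)\,dr\ls\ep q^{-1+2\beta}\ls\ep q^{-\mu}.
\end{equation}

\emph{The coefficients $\chi$ and $a$.} We have $L(r^2\check\chi)=-r^2(\check\chi^2+\phi_L^2)$. As long as $|\check\chi|\leq\ep^{1/2}\vt/v$, \eqref{init} and \eqref{flux} give
\[
v^2|\check\chi|\ls\ep q+\ep q\log(4v/q)+\ep v^{2\beta}\ls\ep\tau .
\]
By continuity $|\check\chi|\ls\ep\vt/v$ on the whole generator. Integrating $L\log(a/r)=\check\chi$ gives $|a/r-1|\ls\ep r/v$.

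\emph{The coefficients $\zeta$, $\chb$ and $c$.} The equations for $a\zeta$, $a\chb$ and $ac$ now give, in this order,
\[
|\zeta|\ls\ep q^{-\mu}v^{-1},\qquad|a\chb+\tfrac12|\ls\ep r/v,\qquad|c|\ls\ep r/v .
\]
Hence $|\check{\chb}|\ls\ep/v$. The equation for $a\zeta$ and Fubini's theorem also give
\[
\int\frac{|\zeta|}r\,dr\ls|\zeta(r_0)|+\int|\phi_L\phi_e|\,dr\ls\ep q^{-1-\mu}.
\]

\emph{The function $\gamma$.} Note that $1+r'/\tau(r)\ls\vt(r')^{-1}$ for $r'\leq r$. The remaining equations of \eqref{tr} therefore give
\[
\gamma\ls\ep q^{-1-\mu}+\sup_\theta\int\Big(\frac{|\zeta|}r+\frac{|\zeta c|}\tau+\frac{\zeta^2+\phi_e^2+|\phi_L\phi_N|}\vt+|\phi_e\phi_N|\Big)dr .
\]
The terms without $\phi_N$ contribute $O(\ep q^{-1-\mu})$. Let $b(u)^2=\sup_\theta\int qv^{-4\beta}\phi_N^2\,dr$, so that $\|b\|_{L^2}\leq\ep^{1/2}$. By Cauchy--Schwarz and \eqref{flux}, the two other terms contribute at most
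\[
\ep^{\frac12}q^{-\frac12}\Big(\int v^{-1+2\beta}\phi_N^2\,dr\Big)^{\frac12}+\ep^{\frac12}q^{-\frac12+\beta}\Big(\int v^{-1}\phi_N^2\,dr\Big)^{\frac12}\ls\ep^{\frac12}q^{-\frac32+3\beta}b .
\]
Since $\beta<\mu$ and $4\beta<1$, we obtain $\|q^{1/2+\beta}\bar\gamma\|_{L^2}\ls\ep$.
\end{proof}

\section{Weighted energy estimate}\label{energy}
In Sections \ref{energy} to \ref{improve}, $R_0$ is admissible. We consider pairs made of a function $w$ and a one-form $\eta$, both Lipschitz and piecewise smooth. We measure the failure of the equations $\eta=dw$ and $\Box_gw=0$ by
\begin{gather*}
G=dw-\eta,\qquad F_1=\dv\eta-d\eta(L,N),\qquad F_2=d\eta(e,N),\\
F_3=\dv\eta+d\eta(L,N),\qquad F_4=d\eta(e,L).
\end{gather*}
For a finite family of such pairs we set, with sums over the family,
\begin{gather*}
\bD=\sum\Big(|\eta|_\cT+\frac{|w|}\tau\Big),\qquad D=\bD+\sum\vt|\eta_N|,\\
\cN^2=\int_\cD WD^2\,du\,dA+\sup_u\int_{C_u}Wq\bD^2dA+\int_\cH Wq\Big(\bD^2+\sum\frac{\eta_N^2}{|R'|}\Big)dA .
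\end{gather*}
The first two terms of $\cN^2$ are $\|\Lambda D\|^2_{L^2L^2}$ and $\|\Lambda\bD\|^2_{L^\infty L^2}$.

\begin{prp}\label{pen}
Assume that, for some function $\cS\geq0$, each pair of the family satisfies $G_L=0$ and
\begin{equation}\label{hyp}
\begin{gathered}
\tau|F_1|+v|F_4|+|G_e|\ls\ep D+\cS,\\
q|F_2|+\tau|F_3|\ls(\ep+q\gamma)D+\cS,\qquad|G_N|\ls\tau\gamma\bD .
\end{gathered}
\end{equation}
If $\ep$ is small in terms of the size of the family and of these constants, then
\[
\cN^2\ls\sum\int_{\Sigma\cap\cD}\Big(v|\eta|^2+\frac{w^2}r\Big)dx+\|\Lambda\cS\|^2_{L^2L^2}.
\]
The same holds for tensor valued pairs, if $G$ and the $F_i$ are defined by covariant derivatives.
\end{prp}

\begin{proof}
The tensor case reduces to the scalar one by taking components in the Cartesian frame. Indeed $F_1=-2\nabla_L\eta(N)+\nabla_e\eta(e)$ and $F_3=-2\nabla_N\eta(L)+\nabla_e\eta(e)$. So $\Gamma(N)$ appears only through $\Gamma(N)\eta_e$ in $F_2$, $\Gamma(N)\eta_L$ in $F_3$ and $\Gamma(N)w$ in $G_N$. By \eqref{Gamma}, these terms and those with $\Gamma(e)$ satisfy \eqref{hyp}.

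\emph{The current.} Let $Q=\eta\otimes\eta-\frac12g^{-1}(\eta,\eta)g$. Let $X=X_q=qN+\tilde qL$, and note that $\tilde q\approx v$ and $\tilde q\geq r$. For any function $h$, the vector field
\[
V_h=(Lh+\chi h)N-(Nh+\chb h)L-\zeta he
\]
is divergence free. It is indeed the divergence of the antisymmetric tensor $hL\wedge N$, since $\dv L=\chi$ and $\dv N=\chb-\omega$. With $\kappa=\beta^2/8$ we set
\[
P=-Q(X,\cdot)-\tfrac12w\eta+V_{w^2/4}+\kappa v^{-1}w^2N .
\]
Its components are
\begin{align*}
P^N&=\tilde q\Big(\eta_L+\frac w{2\tilde q}\Big)^2+\frac q2\eta_e^2+\Big(\frac\chi4-\frac1{4\tilde q}+\frac\kappa v\Big)w^2,\\
P^L&=q\eta_N^2+\frac{\tilde q}2\eta_e^2-\frac{\chb}4w^2-\frac12wG_N,\\
P^e&=-\eta_e\big(\tilde q\eta_L+q\eta_N+\tfrac12w\big)-\tfrac14\zeta w^2 .
\end{align*}
By \eqref{geom}, $\chb<0$ and the coefficient of $w^2$ in $P^N$ is at least $3\kappa/(4v)$. It follows that $\sum P^N\approx q\bD^2+\sum w^2/r$. By \eqref{hyp},
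\begin{equation}\label{wG}
|wG_N|\ls v\gamma\,q\bD^2 .
\end{equation}

\emph{The divergence.} We have $\nabla^\alpha Q_{\alpha\beta}X^\beta=\eta(X)\dv\eta+d\eta(\eta,X)$ and $\tr Q=-\frac12g^{-1}(\eta,\eta)$. With \eqref{DX} this gives
\begin{align*}
\dv\big(Q(X,\cdot)+\tfrac12w\eta\big)={}&q\eta_NF_1+q\eta_eF_2+\tilde q\eta_LF_3+\tilde q\eta_eF_4+\tfrac14w(F_1+F_3)\\
&+\tfrac12(G_e\eta_e-G_N\eta_L)-Q(L,\pi_N)+Q(e,\pi_e)\\
&+(1-q')Q(L,E_0).
\end{align*}
The last term is nonnegative. The quantities $F_2$, $F_3$ and $G_N$ are multiplied only by factors which are controlled by $\bD$. By \eqref{pi}, $|Q(L,\pi_N)|\ls q\gamma\bD^2$ and $|Q(e,\pi_e)|\ls\ep D^2$. So all the terms but the last are $O(\mathcal E)$, where
\[
\mathcal E=\ep D^2+\cS D+q\gamma D\bD+\gamma\sum P^N .
\]
Next, we have $Nv=O(v\gamma)$ and $ev=c$, so
\begin{gather*}
\dv(v^{-1}w^2N)\leq2v^{-1}w\eta_N+C\mathcal E,\\
P(\log W)=-\frac\beta qP^N-\frac\beta v\big(P^L+(Nv)P^N+cP^e\big)=-\frac\beta qP^N-\frac\beta vP^L+O(\mathcal E).
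\end{gather*}
By the choice of $\kappa$,
\[
2\kappa\frac{|w\eta_N|}v\leq\frac{\beta\kappa}4\frac{w^2}{qv}+\frac\beta2\frac qv\eta_N^2 .
\]
Summing over the family, we obtain for some $c_0>0$
\begin{equation}\label{divP}
\sum\dv(WP)\leq W(-c_0D^2+C\mathcal E).
\end{equation}

\emph{The boundary terms.} We integrate \eqref{divP} over the part of $\cD$ below a cone $C_u$. The flux through a cone is $\int WP^NdA$, and $P^N$ is continuous across $C_0$. Near the axis, $P(r)=P^L+(Nr)P^N+cP^e$ is bounded, because the two terms $\pm w^2/(8r)$ cancel. So the axis contributes nothing. The flux through $\Sigma$ is bounded by the initial norm, by \eqref{wG} and \eqref{init}. The flux through $\cH$ is
\[
\int_\cH W\Big(\frac{Nr-R'}{|R'|}P^N+\frac{P^L+cP^e}{|R'|}\Big)dA .
\]
The term $cP^e$ is absorbed by the positive terms, since $|c|\ls\ep$. So is the term $wG_N$, by \eqref{wG} and $v\gamma\leq\ep^{1/2}|R'|$. By \eqref{timef}, this flux therefore controls the last term of $\cN^2$.

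Finally, Cauchy--Schwarz gives
\[
\int_\cD W\mathcal E\ls\big(\ep+\|q^{\frac12}\bar\gamma\|_{L^2}\big)\cN^2+\cN\|\Lambda\cS\|_{L^2L^2}+\|\bar\gamma\|_{L^1}\sup_u\int_{C_u}W\sum P^NdA .
\]
By Proposition \ref{pgeom}, the first and last terms can be absorbed.
\end{proof}

Let $\Box_g\varphi=0$ and $\psi=d\varphi$. For the pair $(\varphi,\psi)$, $G$ and the $F_i$ vanish. Hence
\begin{equation}\label{level0}
\|\Lambda|\psi|_\cV\|_{L^2L^2}+\|\Lambda(|\psi|_\cT+|\varphi|/\tau)\|_{L^\infty L^2}\ls I_0 .
\end{equation}

\section{Commutation with the vector fields and $L^2$ estimate}\label{comm}
We keep $\psi=d\varphi$ and write $\Psi=\nabla\psi$. For $X=X_f$, with $f=u+2$ or $f=u+3$, we introduce the pair with values in two-forms
\[
w=X\wedge\psi,\qquad\eta(A)=X\wedge\nabla_A\psi+A\wedge\psi .
\]
In Minkowski space, the components of $w$ are the derivatives of $\varphi$ along Lorentz fields, and $\eta=dw$. We use two values of $f$ because $|u+2|+|u+3|\approx q$. In this section and the next, $D$, $\bD$ and $\cN$ refer to the family made of these two pairs and of $(\varphi,\psi)$.

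\begin{prp}\label{level1}
We have $\cN\ls I_1$. Moreover, for $2\leq p<\infty$,
\[
\big\|\Lambda(|\psi|_\cT+\vt^{\frac12}|\psi|_\cV)\big\|_{L^\infty L^p}\ls_pI_1 .
\]
\end{prp}

\subsection{Pointwise estimates}
Recall that $\tilde f\approx v$. We calculate
\begin{align*}
w(N,e)&=-\tilde f\psi_e,&w(L,N)&=\tilde f\psi_L-f\psi_N,\\
\eta_L(N,e)&=-\tilde f\Psi_{Le}-\psi_e,&\eta_L(L,N)&=\tilde f\Psi_{LL}-f\Psi_{LN}+\psi_L,\\
\eta_e(N,e)&=-\tilde f\Psi_{ee}-\psi_N,&\eta_e(L,N)&=\tilde f\Psi_{Le}-f\Psi_{Ne},\\
\eta_N(N,e)&=-\tilde f\Psi_{Ne},&\eta_N(L,N)&=\tilde f\Psi_{LN}-f\Psi_{NN}-\psi_N .
\end{align*}
The wave equation reads $\Psi_{ee}=2\Psi_{LN}$. Reading these identities in order, we get
\begin{equation}\label{point}
\begin{gathered}
|\psi|_\cV+\vt^{-1}|\psi_e|\ls\bD,\qquad v(|\Psi_{Le}|+|\Psi_{LL}|)\ls\vt\bD,\\
v(|\Psi_{ee}|+|\Psi_{LN}|)\ls\vt^{-1}\bD,\qquad q|\Psi_{Ne}|\ls\bD,\qquad v|\Psi_{Ne}|+q|\Psi_{NN}|\ls\vt^{-1}D .
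\end{gathered}
\end{equation}
In particular
\begin{equation}\label{star}
\psi=O_*(\bD),\qquad v\nabla_L\psi,\ \tau\nabla_e\psi,\ q\nabla_N\psi=O_*(D).
\end{equation}

We also need the derivatives of the components of $\psi$. By \eqref{conn}, $L$ acts only on $\psi$, and
\[
e\psi_L=\Psi_{Le}+\chi\psi_e-\zeta\psi_L,\qquad e\psi_e=\Psi_{ee}+\chi\psi_N+\chb\psi_L,\qquad e\psi_N=\Psi_{Ne}+\chb\psi_e+\zeta\psi_N .
\]
Suppose $r\geq q$. Then $\tilde f\chi=1+O(\vt)$; this is where the stronger bound on $\check\chi$ is used. So $\tilde f(\Psi_{ee}+\chi\psi_N)=-\eta_e(N,e)+O(\bD)$. With \eqref{point} we obtain, for $r\geq q$,
\begin{equation}\label{ang}
\begin{aligned}
|h|+v|Lh|+|\partial_\theta h|&\ls\bD&&\text{if }h=\vt^{-1}\psi_L\text{ or }h=\psi_e,\\
|h|+v|Lh|+\vt|\partial_\theta h|&\ls\bD,\quad|\partial_\theta h|\ls D&&\text{if }h=\vt\psi_N .
\end{aligned}
\end{equation}
For $r\leq q$ we have $\vt\approx1$, and the three components satisfy
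\begin{equation}\label{angaxis}
|\partial_\theta h|\ls\frac rv\bD+|\psi|_\cV .
\end{equation}

\subsection{A Sobolev inequality}
\begin{lm}\label{sob}
For $2\leq p<\infty$ we have $\|\Lambda(|\psi|_\cT+\vt^{1/2}|\psi|_\cV)\|_{L^\infty L^p}\ls_p\cN+I_1$.
\end{lm}
\begin{proof}
Fix $u$. If $R(u)\geq4q$, we cover $\{2q\leq r\leq R(u)\}$ by annuli $\{r_1\leq r\leq2r_1\}$ contained in it, with bounded overlap. On each of them the weights are comparable to constants. For $\vt^{-1}\psi_L$ and $\psi_e$ we use \eqref{ang} and the embedding $H^1\subset L^p$ in the variables $(r/r_1,\theta)$. For $\vt\psi_N$ we use the variables $(r/r_1,\theta/\vt(r_1))$, which costs a factor $\vt^{1/p-1/2}\ls\vt^{-1/2}$. We sum with $\ell^2\subset\ell^p$.

It remains to treat $r_0\leq r\leq r_2=\min(R(u),4q)$. This piece may be thin, so we enlarge it. Continue $C_u$ outwards along $\cH$, and then along $\Sigma$. We obtain a graph $\tilde C_u$ over $\{|x|\geq r_0\}$, on which the retarded time is a $\frac43$-Lipschitz function of $r$. On the part $r_0\leq r\leq r_2+q/4$ of this graph, the values of $q$ and $v$ are comparable to $q(u)$. The base is a disc or an annulus of size and thickness $\approx q$, so the rescaled embedding $H^1\subset L^p$ holds with a uniform constant.

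On $\cH$ the tangent vectors are $r^{-1}\partial_\theta$ and $\partial_r+\partial_u/R'$, where $\partial_u=N-(Nr)L-(N\theta)\partial_\theta$. Since $v\gamma\ls|R'|$, they are combinations of $L$, $e$ and $N/R'$ with bounded coefficients. By \eqref{point} and \eqref{Gamma}, the tangential derivatives of the Cartesian components of $\psi$ are therefore
\[
O(\bD/q)\ \text{ on }C_u,\qquad O\Big(\big(\bD+\textstyle\sum|\eta_N|/|R'|\big)/q\Big)\ \text{ on }\cH .
\]
These are controlled by $\cN$. The part on $\Sigma$ is controlled by $I_1$.
\end{proof}

\subsection{Proof of Proposition \ref{level1}}
Since $f'=1$, \eqref{DX} gives $G(A)=\pi_A\wedge\psi$. We have $d\psi=0$ and $\Box_g\psi=\Ric\,\psi$, and therefore
\begin{align*}
d\eta(A,B)&=\pi_A\wedge\nabla_B\psi-\pi_B\wedge\nabla_A\psi+X\wedge\Rm(A,B)\psi,\\
\dv\eta&=\pi_e\wedge\nabla_e\psi-\pi_N\wedge\nabla_L\psi+X\wedge\Ric\,\psi .
\end{align*}
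No derivative of $\pi$ appears.

\paragraph{The terms with $\pi$}
Up to curvature terms,
\begin{align*}
F_1&=\pi_e\wedge\nabla_e\psi,&F_2&=\pi_e\wedge\nabla_N\psi-\pi_N\wedge\nabla_e\psi,\\
F_4&=\pi_e\wedge\nabla_L\psi,&F_3&=\pi_e\wedge\nabla_e\psi-2\pi_N\wedge\nabla_L\psi .
\end{align*}
By \eqref{wedge} and \eqref{pi}, $|\pi_e\wedge O_*(m)|\ls\ep m$ and $|\pi_N\wedge O_*(m)|\ls\tau\gamma m$. With \eqref{star} and $q/\tau=\tau/v=\vt$, these terms and $G$ satisfy \eqref{hyp}.

\paragraph{The curvature terms}
The frame $(\vt^{-1}L,\vt N,e)$ has the same products as $(L,N,e)$. Moreover $|X\wedge\alpha|\ls v|\alpha|_\cV$ for any one-form $\alpha$. So by \eqref{riem} we can take for $\cS$ the weight $\tau v$ times a sum of products of three components in this frame, two of $d\phi$ and one of $\psi$.

The three factors cannot all be $N$ components. Indeed, give the weights $1,0,-1$ to $N,e,L$. The formulas are invariant under boosts of the frame, and the components of $\Rm(A,B)\psi$ and $\Ric\,\psi$ have weight at most $2$.

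Let $\mathcal A=\Lambda(|d\phi|_\cT+\vt^{\sigma/2}|d\phi|_\cV)$ and $\mathcal B=\Lambda(|\psi|_\cT+\vt^{1/2}|\psi|_\cV)$. Since one factor is tangential, and $\tau v\Lambda^{-2}=(W\tau)^{-1}$,
\[
\Lambda\cS\ls\frac{\vt^{-\frac{1+\sigma}2}}{W\tau}\mathcal A^2\mathcal B\ls q^{2\beta-1}\vt^{\frac{1-\sigma}2-2\beta}\mathcal A^2\mathcal B\ls q^{2\beta-1}\mathcal A^2\mathcal B .
\]
We have $p_0>4$, and $q^{2\beta-1}$ belongs to every $L^p(du/q)$. Hölder's inequality, \eqref{BA} and Lemma \ref{sob} give
\[
\|\Lambda\cS\|_{L^2L^2}\ls\|\mathcal A\|^2_{L^{p_0}L^{p_1}}\|\mathcal B\|_{L^\infty L^{p_2}}\ls\ep(\cN+I_1).
\]

\paragraph{Conclusion}
On $\Sigma$, the wave equation expresses $\Psi$ through $\partial^2\varphi_0$, $\partial\varphi_1$, and the products of $\partial k$ and $K$ with $\partial\varphi_0$ and $\varphi_1$. Also $H^1$ embeds in $L^2(dx/r)$ near the origin. So the initial term in Proposition \ref{pen} is $O(I_1^2)$, and $\cN\ls I_1+\ep\cN$. Since $\cD$ is compact, $\cN$ is finite, and so $\cN\ls I_1$. The second estimate follows from Lemma \ref{sob}. \qed

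\section{Improvement of the bootstrap assumption}\label{improve}
\begin{proof}[Proof of Proposition \ref{plin}]
The bound on $\cY_3$ follows by Hölder's inequality from the $L^2L^2$ bound in \eqref{level0} and the $L^\infty L^{p_2}$ bound in Proposition \ref{level1}.

Let $h$ be one of $\vt^{-1}\psi_L$, $\psi_e$, $\vt\psi_N$. Put $D^*=\bD$ in the first two cases and $D^*=D$ in the third, and let
\[
Z=D^*+\mathbf 1_{r\leq q}(v/r)^{\frac1{2\sigma}}|\psi|_\cV .
\]
On each circle, $\sup_\theta h^2\ls\int|h|(|h|+|\partial_\theta h|)\,d\theta$. By \eqref{ang} and \eqref{angaxis},
\[
\frac vr|h|\big(|h|+|\partial_\theta h|\big)\ls|h|D^*+\mathbf 1_{r\leq q}\frac vr|h||\psi|_\cV\ls|h|^{2-2\sigma}Z^{2\sigma}.
\]
For $h=\psi_e$ we gain a further factor $\vt^{2\sigma-1}$, since $|\psi_e|\ls\vt\bD$. Hölder's inequality then gives, with norms in $L^2(C_u,dA/v^2)$,
\begin{equation}\label{trace}
\int Wqv\,\sup_\theta h^2\,dr\ls\|\Lambda h\|^{2-2\sigma}\|\Lambda Z\|^{2\sigma}.
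\end{equation}
If $h=\psi_e$, we may insert $\vt^{1-2\sigma}$ in the integral on the left.

We have $\frac1{2\sigma+1}+\frac1{p_2}=\frac12$. The function $(v/r)^{1/(2\sigma)}$ is bounded in $L^{2\sigma+1}(\{r\leq q\},dA/v^2)$, because $2\sigma+1<4\sigma$. So Proposition \ref{level1} gives $\|\Lambda Z\|\ls\|\Lambda D^*\|+I_1$.

For the two tangential components, the right-hand side of \eqref{trace} is thus $O(I_0^{2-2\sigma}I_1^{2\sigma})$ for every $u$. Since
\[
Wqv\,\vt^{-2}\gtrsim v^{2-2\beta},\qquad Wqv\,\vt^{1-2\sigma}\gtrsim vq^{1-2\beta}\vt^{2\beta+1-2\sigma}\gtrsim vq^{1-2\beta},
\]
this bounds $\cY_1$. For $h=\vt\psi_N$ we integrate \eqref{trace} against $q^{-2\beta}du/q$, which is a finite measure, and use the $L^2L^2$ bounds. Since $q^{-2\beta}Wv\vt^2\gtrsim qv^{-4\beta}$, this bounds $\cY_2$.
\end{proof}

\section{Extension of the solution}\label{ext}
We prove Proposition \ref{pext}. Constants may now depend on $R_*$ and on the smooth data, but not on $R_0<R_*$. In particular all the weights are comparable to one. We write $\psi=d\phi$.

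\paragraph{Higher derivatives}
Cut off the data of $\phi$ outside a large disc. By Proposition \ref{pen} this does not change the solution of the linear equation in $\cD$. Proposition \ref{level1} then bounds $\nabla\psi$ in $L^2(\cD)$, and $\psi$ in $L^p(\cD)$ for every $p<\infty$.

Let $1\leq j\leq12$. Assume that $\nabla^j\psi$ is bounded in $L^2(\cD)$, and that the lower derivatives are bounded in every $L^p(\cD)$. Apply Proposition \ref{pen} to $(w,\eta)=(\nabla^j\psi,\nabla^{j+1}\psi)$. Here $G=0$, and by \eqref{riem} we can take
\[
\cS=C\sum_{j_1+j_2+j_3=j}|\nabla^{j_1}\psi||\nabla^{j_2}\psi||\nabla^{j_3}\psi| .
\]
As in Lemma \ref{sob}, the norm of $w$ in $L^p(\tilde C_u\cap\{r\leq R_*+1\})$ is $O(1+\cN)$ for every $p<\infty$. Therefore
\[
\cN\ls1+\|w\|_{L^3(\cD)}\ls1+\|w\|_{L^2(\cD)}^{\frac12}\|w\|_{L^6(\cD)}^{\frac12}\ls1+\cN^{\frac12}.
\]
So $\cN$ is bounded and the induction continues. It has finitely many steps, so the smallness required of $\ep$ is fixed.

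The embedding $W^{1,4}\subset L^\infty$ on $\tilde C_u$ now bounds $\nabla^j\psi$, and hence $\nabla^j\Rm$, in $L^\infty(\cD)$ for $j\leq11$. By Section \ref{transport}, $\gamma$ is bounded. So are $R'$, $\Gamma$, the differential of $\Phi$ and its inverse. By \eqref{timef} there is $\alpha>0$ such that $d\mathbf t(A)\gtrsim|A|$ whenever $|(A^1,A^2)|\leq(1+2\alpha)A^0$.

\paragraph{A disc below the boundary}
Let $x_*$ be a point of the closure of $\bigcup\cD_{R_0}$ which is not on $\Sigma$. Let $p$ be the image of a point of some $\cD_{R_0}$ close to $x_*$. In the Cartesian frame at $p$, consider the truncated cone
\[
\mathcal K=\{z:\ |(z^1,z^2)|\leq(1+\alpha)|z^0|,\ -d\leq z^0\leq0\},
\]
where $d$ is small and independent of $p$. Along the geodesics $\exp_p(\lambda z)$, $z\in\mathcal K$, the Cartesian components of the velocity change by $O(d)|z|$. So $\mathbf t$ decreases, and these geodesics stay in $\Phi(\cD)$ and away from $\Sigma$. By the Jacobi equation and the curvature bounds, $\exp_p^*g$ is bounded in $C^{10}(\mathcal K)$ and equals the Minkowski metric up to $O(|z|^2)$. Let $\Delta$ be the base of $\mathcal K$.

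We claim that $\exp_p$ embeds $\Delta$ as an acausal disc. Suppose that a causal curve, possibly constant, joins the images of $z,z'\in\Delta$. It lies in $\Phi(\cD)$ by Lemma \ref{embed}. Its length is bounded by the variation of $\mathbf t$, hence is $O(|z-z'|)$. Close it up with the image of the segment $[z,z']$. Near $x_*$ the region $\cD$ is the subgraph of a uniformly Lipschitz function, so this loop bounds a disc of area $O(|z-z'|^2)$.

The Cartesian coframe has bounded exterior derivative. By Stokes' formula, its integral along the causal curve is $z'-z+O(d|z-z'|)$. This integral is a causal vector or zero, while $z'-z$ is horizontal. So $z=z'$, and the curve is constant. This proves the claim.

\paragraph{Conclusion}
The domain of dependence of $\exp_p(\Delta)$ in $M$ is the maximal development of its data. Rescale by $1/d$ and subtract the constant $\phi(p)$. These data are then $O(d)$-close in $C^8$ to the flat disc of radius $1+\alpha$. The development of the flat disc contains a neighbourhood of the point at height one above its centre. By Cauchy stability, for $d$ small, $\exp_p$ is defined on a ball whose radius does not depend on $p$.

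Take $p$ on the generator which leads to $x_*$, or on the axis if $x_*$ is on the axis. If $p$ is close enough to $x_*$, this geodesic extends beyond $x_*$. The bound $a/r\geq\frac12$ persists by continuity, so $x_*\in\mathcal O$. This concludes the proof of Proposition \ref{pext}. \qed

\appendix
\section{Construction of the initial data}
We prove Corollary \ref{free}, with $s<1$. The ansatz is Huneau's \cite{H1}; we redo the fixed point in norms which give pointwise bounds. In this appendix $r=|x|$, $(e_r,e_\theta)$ is the polar frame, and $\ep$ is the norm of $(\phi_0,\dot\phi)$. With $K=e^\lambda H$, the equations \eqref{constraints} become
\[
\Delta\lambda=\det H-\tfrac12(\dot\phi^2+|\nabla\phi_0|^2),\qquad\dv H-\nabla\tr H+H\nabla\lambda=-\dot\phi\nabla\phi_0 .
\]
Let $\Upsilon(r)$ be a cut-off equal to $0$ for $r\leq1$ and to $1$ for $r\geq2$. We look for
\[
\lambda=-\alpha\Upsilon\ln r+\tilde\lambda,\qquad H=H_0+\tilde H,\qquad H_0=\frac\Upsilon r(P\cdot e_r)\,e_\theta\otimes e_\theta,
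\]
with $\alpha\in\R$, $P\in\R^2$ and $\tilde H_{ij}=\partial_iY_j+\partial_jY_i-\delta_{ij}\dv Y$. We have $\det H_0=0$, $H_0e_r=0$ and $\dv H_0-\nabla\tr H_0=-r^{-1}\Upsilon'(P\cdot e_r)e_r$. The system therefore reads
\begin{align*}
\Delta\tilde\lambda&=\alpha\Delta(\Upsilon\ln r)-\tfrac12(\dot\phi^2+|\nabla\phi_0|^2)+\det(H_0+\tilde H),\\
\Delta Y&=r^{-1}\Upsilon'(P\cdot e_r)e_r-\dot\phi\nabla\phi_0-H_0\nabla\tilde\lambda-\tilde H\nabla\lambda .
\end{align*}
The first terms on the right have integrals $2\pi\alpha$ and $\pi P$.

Let $p=1/(1-s)>2$ and $\|h\|=\sup_j2^{5j/2}\|(\Upsilon_jh)(2^j\cdot)\|_{L^p}$. If $\int h=0$, the logarithmic potential of $h$ satisfies
\[
|\Delta^{-1}h|+\langle x\rangle|\nabla\Delta^{-1}h|\ls\langle x\rangle^{-\frac12}\|h\| .
\]
To see this, subtract the value of the kernel at the origin for sources in $\{|x'|\leq|x|/2\}$, and use Hölder's inequality elsewhere. Since $H^s\subset L^{2p}$, the terms which are quadratic in $(\dot\phi,\nabla\phi_0)$ have norm $O(\ep^2)$.

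Given $(\alpha,P,\tilde\lambda,\tilde H)$, we insert them in the nonlinear terms, choose new values of $\alpha$ and $P$ so that both right-hand sides have integral zero, and solve. On the set
\[
|\alpha|+|P|\leq C\ep^2,\qquad|\tilde\lambda|+\langle x\rangle(|\nabla\tilde\lambda|+|\tilde H|)\leq C\ep^2\langle x\rangle^{-\frac12},
\]
the nonlinear terms have norm $O(\ep^4)$ and Lipschitz constant $O(\ep^2)$. So this map is a contraction. Its fixed point is smooth by elliptic regularity.

Finally set $\rho=\int_0^re^{-\alpha\Upsilon\ln r'}dr'$. Then $\bar g=e^{2\tilde\lambda}(d\rho^2+A^2d\theta^2)$, where $A=r\,d\rho/dr$. Both $A/\rho-1$ and $\rho\partial_\rho(A/\rho)$ are $O(\ep^2)$, and they vanish near the origin. So the data are $(C\ep^2,\frac14)$-conical in the coordinates $(\rho,\theta)$. After rescaling, this change of variables is uniformly smooth on dyadic annuli, and $e^{-\tilde\lambda}$ is uniformly Lipschitz there. Since $\rho\approx r^{1-\alpha}$ at infinity and $\delta>-\frac12$, \eqref{small} holds with $C\ep$ in place of $\ep$. \qed

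\section{Einstein--Rosen waves with a caustic}
We prove Proposition \ref{sharp}. A radial solution $\phi(\bar t,\bar r)$ of the flat wave equation gives a solution of \eqref{sys} (see \cite{ABS}), with
\[
g=e^{2\Omega}(-d\bar t^2+d\bar r^2)+\bar r^2d\bar\theta^2,\qquad\Omega=\frac12\int_0^{\bar r}(\phi_{\bar t}^2+\phi_{\bar r}^2)\,\bar r\,d\bar r .
\]
Let $f$ be the free wave with data $(f_0,0)$, where $f_0\in C_c^\infty$ is radial and $f_0(0)=1$. It satisfies $|\partial^jf|\ls\langle\bar t\rangle^{-1/2}\langle|\bar t|-\bar r\rangle^{-1/2-j}$. For small $h$ we take
\[
\phi=E^{\frac12}\sum_\pm f\Big(\frac{\bar t\pm1}h,\frac{\bar r}h\Big),\qquad E=h^{s+\frac12}.
\]
Then $\Omega=O(E)$ everywhere. The solution is even in $\bar t$, so $K=0$ and $\phi_1=0$ at $\bar t=0$.

At that time $\phi_0$ is supported in $\{\bar r\leq2\}$, and $|\Omega|\ls E\min(\bar r,1)$, $|\partial_{\bar r}\Omega|\ls E/h$. Use the Cartesian coordinates associated with the geodesic radius $\int e^\Omega d\bar r$, and translate them so that $O$ is a point with $\bar r=1$. The data are then $(CE,1)$-conical. Conservation of the flat energies gives $\|\phi_0\|_{H^1}\ls E^{1/2}$ and $\|\phi_0\|_{H^2}\ls E^{1/2}/h$. By interpolation,
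\[
\|\phi_0\|^2_{H^{1+s}}\ls Eh^{-2s}=h^{\frac12-s}\longrightarrow0 .
\]

The generator of $C_0$ directed towards the centre of symmetry is the complete geodesic $\bar r=|\bar t-1|$, and $dr/d\bar t=1+O(E)$ along it. On this geodesic $\phi\geq\frac34E^{1/2}$ at $\bar t=1$. For a large fixed $C$, we have $|\phi|\leq\frac12E^{1/2}$ at $\bar t=1+Ch$. By Cauchy--Schwarz,
\[
\int_{1/2}^\infty\phi_L^2\,dr\gtrsim\frac Eh\longrightarrow\infty .
\]
Suppose that $a>0$ for all $r>0$. By \eqref{tr} the function $a$ is concave, so $0\leq\chi\leq1/r$. The equation for $\chi$ then gives $\int_{1/2}^\infty\phi_L^2\,dr\leq2$, which is a contradiction for small $h$. \qed

\end{document}
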